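\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\G{\mathcal{G}}
\def\re{\operatorname{Re}}

\begin{document}

\title[]{Bohr Chaos and the Converse of Sarnak's Conjecture for Analytic Diffeomorphisms in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real-analytic diffeomorphism of a closed three-dimensional manifold with positive topological entropy is Bohr chaotic: it is linearly disjoint from no non-trivial sequence. In particular it correlates with the M\"obius function, so the converse of Sarnak's conjecture holds for these maps. No hyperbolicity is assumed. Measures of positive entropy with a zero Lyapunov exponent are divided into flat ones and twisted ones. A flat measure is shown to live on an invariant family of analytic surfaces. For a twisted measure, a fractal uncertainty principle allows orbits to be steered in the neutral direction with exponential precision.
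\end{abstract}

\maketitle

\section{\bf Introduction}

Let $T$ be a continuous map of a compact metric space $X$ into itself. A sequence of complex numbers ${\bf c}=(c_n)$ is {\em linearly disjoint} from $(X,T)$ if
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N c_nf(T^nx)=0
$$
for all $f\in C(X)$ and all $x\in X$. Sarnak's conjecture~\cite{Sa} asserts that the M\"obius function $\mu$ has this property whenever $T$ has zero topological entropy. Fan and Jiang~\cite{FJ} showed that many natural systems of zero entropy are linearly disjoint from every oscillating sequence, and so from $\mu$.

The converse question is whether disjointness from $\mu$ forces the entropy to vanish. For general systems it does not: Downarowicz and Serafin~\cite{DS1,DS2} built subshifts of positive entropy from which $\mu$ is linearly disjoint. Ferenczi, Ku{\l}aga-Przymus and Lema\'nczyk~\cite[Question 3]{FKL} asked what happens for diffeomorphisms.

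Karagulyan~\cite{Kar} deduced the converse for $C^{1+\alpha}$ surface diffeomorphisms from Katok's horseshoe theorem~\cite{Ka}. Fan, Fan, Ryzhikov and Shen~\cite{FFRS} called a system {\em Bohr chaotic} if no non-trivial sequence is linearly disjoint from it. They proved this for systems with a horseshoe and for affine toral maps of positive entropy. Recently Hou, Lin and Tian~\cite{HLT} proved it for systems with a semi-horseshoe, which include the uniformly partially hyperbolic diffeomorphisms.

These results leave open the general case in dimension three. There a measure of positive entropy can have a zero Lyapunov exponent, and the map need have neither a periodic point nor a continuous invariant splitting. Lin and Tian~\cite{LT} have shown that positive entropy is a weak condition on a smooth map in this dimension: even Katok's intermediate entropy conjecture fails. On the other hand, the work of Gao and Shen~\cite{GS} on expanding circle maps shows that positive entropy and analyticity together can be very restrictive.

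In this paper we prove that {\em every real-analytic diffeomorphism of a closed three-dimensional manifold with positive topological entropy is Bohr chaotic}. Thus the converse of Sarnak's conjecture is true for all such maps, and it remains true with any non-trivial sequence in place of $\mu$.

The paper is arranged as follows. In Section 2, we give a criterion for Bohr chaos (Proposition~\ref{marker}). In Section 3, we show that a measure of positive entropy with a zero exponent is either flat or twisted (Proposition~\ref{dich}). The normal forms used there are adapted from Tsujii and Zhang~\cite{TZ} and from Eskin, Potrie and Zhang~\cite{EPZ}. In Section 4, we prove that the formal surfaces attached to a flat measure converge (Proposition~\ref{conv}), and we obtain correlated orbits by random exchanges inside them (Theorem~\ref{flat}). In Section 5, we prove an uncertainty principle for a twisted measure (Proposition~\ref{fup}). Its induction on scales follows Dolgopyat~\cite{Do} and Dyatlov and Jin~\cite{DJ}, but positive entropy has to replace their regularity assumptions. In Section 6, we use it to correct errors in the neutral direction at an exponential rate (Proposition~\ref{steer}), which settles the twisted case (Theorem~\ref{twist}). In Section 7, we deduce the main result (Theorem~\ref{main}) and its consequence for the M\"obius function (Corollary~\ref{mob}).

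\section{\bf Bohr Chaos and Markers}

\begin{definition}
A sequence ${\bf c}$ is a {\em weight} if
$$
0<\limsup_{N\to\infty}\frac1N\sum_{n=1}^N|c_n|<\infty .
$$
A system is {\em Bohr chaotic} if no weight is linearly disjoint from it.
\end{definition}

Weights are bounded in~\cite{FFRS}. The present definition also allows the growth condition of~\cite{FJ}. After multiplying a weight by a fourth root of unity, we may and do assume that
\begin{equation}\label{pos}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\max(\re c_n,0)>0 .
\end{equation}

\begin{definition}
A function $f\in C(X)$ is a {\em marker of period $N$} if for every sequence $(\epsilon_r)_{r\ge0}$ of zeros and ones there is $x\in X$ such that $f(T^{rN}x)=\epsilon_r$ for all $r\ge 0$, and $f(T^nx)=0$ for all other $n\ge0$.
\end{definition}

\begin{proposition}\label{marker}
A homeomorphism with a marker is Bohr chaotic.
\end{proposition}

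\begin{proof}
The inequality (\ref{pos}) survives restriction to some residue class $l$ modulo the period $N$. Put $\epsilon_r=1$ exactly when $\re c_{rN+l}>0$, and use the point $T^{-l}x$.
\end{proof}

\begin{example}\label{homo}
A diffeomorphism with a transverse homoclinic point $q$ has a marker. Indeed, let $N$ be a large multiple of the period of the saddle. The shadowing lemma gives an orbit which is very close to $q$ at the times $rN$ with $\epsilon_r=1$, and outside a fixed neighbourhood of $q$ at all other times.
\end{example}

\section{\bf Flat Measures and Twisted Measures}

In Sections 3--6, $T$ is a real-analytic diffeomorphism of a closed three-dimensional manifold $M$, and $\nu$ is an ergodic measure with entropy $h>0$ and Lyapunov exponents $\lambda,0,-\sigma$, where $\lambda,\sigma>0$. We use Pesin theory~\cite{BP} and the following two facts. Put $B(z,N,r)=\{w: d(T^lz,T^lw)\le r,\ 0\le l\le N\}$.

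\begin{itemize}
\item[(F1)] (Ledrappier and Young~\cite{LY}.) There is a measurable partition $\xi^u$ such that almost every $\xi^u(z)$ is a bounded neighbourhood of $z$ in the unstable curve $W^u(z)$, the partitions $U_m=T^{-m}\xi^u$ increase to the partition into points, and $H_\nu(U_1|U_0)=h$. The conditional measures have local dimension $h/\lambda$. The same holds for $T^{-1}$ with a partition $\xi^s$. We put $S_m=T^{-m}\xi^s$, which becomes finer as $m$ decreases.
\item[(F2)] (Brin and Katok~\cite{BK}; Ben Ovadia and Rodriguez Hertz~\cite{BR}.) For almost every $z$, the upper and lower limits in $N$ of
$$
-\tfrac1N\log\nu(B(z,N,r))\quad\hbox{and}\quad -\tfrac1N\log\nu(B(z,N,e^{-rN}))
$$
all tend to $h$ as $r\to0$.
\end{itemize}

Statements about points of a leaf are understood almost everywhere for the conditional measures. A positive measurable function $C$ is {\em tempered} if $\log C(T^mz)=o(|m|)$ almost everywhere. This holds whenever $C\circ T/C$ is bounded above.

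Embed $M$ in a Euclidean space. We orient the unit Oseledets vectors $e^u,e^s,e^c$ so that their inner products with one fixed vector are positive. For almost every choice of that vector these products have integrable logarithms, and so are tempered. Let $u_z,s_z,\kappa_z$ be the factors by which $D_zT$ multiplies this frame.

The graph transform for holomorphic graphs and Koenigs linearization give analytic charts $(x,y,t)$, centred at almost every $z$ with frame $(e^u,e^s,e^c)$. In them $W^u(z)$ and $W^s(z)$ are the $x$-axis and the $y$-axis, and $T$ is linear on these axes. The charts and $T$ extend holomorphically, with tempered bounds, to balls of tempered radii. The same will be true of all changes of charts and all $O$-terms. The coordinate $x=x_z$ extends by the dynamics to the whole of $W^u(z)$, and two such coordinates on one leaf differ by an affine map. The same applies to $y$.

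\begin{lemma}\label{charts}
The charts can be chosen so that $T$ has the form
\begin{equation}\label{nf}
\begin{aligned}
x'&=u_zx+O(x^2+t^2),\\
y'&=s_zy+O(y^2+t^2),\\
t'&=\kappa_zt+P_z(x,y)+O(t^2+|xyt|),
\end{aligned}
\end{equation}
where $P_z$ is divisible by $xy$.
\end{lemma}

\begin{proof}
Consider the derivative of $T$ on the normal bundle of the $x$-axis. Pushing the $t$-direction forward from the remote past gives an invariant analytic line field $y=d_z(x)t$ with $d_z(0)=0$. Replace $y$ by $y-d_z(x)t$. The normal derivative is now triangular. If $\tilde s(x)$ is a diagonal entry, the product of $\tilde s(x)/\tilde s(0)$ along the backward orbit converges, and dividing the corresponding coordinate by it makes that entry constant.

Now do the same along the $y$-axis for $T^{-1}$. This second change fixes the plane $y=0$ and the function $y$, and alters $t$ by $O(yt)$. So it preserves the first normalization.
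\end{proof}

Along the $x$-axis, vectors tangent to the plane $y=0$ grow subexponentially under $T^{-1}$. So this plane is tangent to $E^u\oplus E^c$ at every regular point $b$ of the axis, and $W^s(b)$ is locally a graph over $y$. Likewise $W^u(a)$ is locally a graph over $x$ for $a\in W^s(z)$.

\begin{definition}
Charts satisfying (\ref{nf}) have {\em order} $(i,j)$ if, for almost all $b\in W^u(z)$ and $a\in W^s(z)$ near $z$,
$$
t=\psi_z(b)y^j+O(y^{j+1})\ \hbox{ on } W^s(b),\qquad t=\varphi_z(a)x^i+O(x^{i+1})\ \hbox{ on } W^u(a).
$$
\end{definition}

The functions $\psi_z,\varphi_z$ are the templates of~\cite{TZ,EPZ}. The charts of Lemma~\ref{charts} have order $(1,1)$.

Suppose that the order is $(i,j)$. Then $P_z$ is divisible by $x^iy^j$. Indeed, a leading term $p(x)y^l$ with $l<j$ would have $p=0$ almost everywhere for a measure without atoms, and similarly in the other variable.

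Call a monomial $x^ly^k$ {\em resonant} if $l\lambda=k\sigma$. A change $t\mapsto t-q_z(x,y)$, with $q_z$ divisible by $x^iy^j$, preserves (\ref{nf}) and the order. It adds
$$
\kappa_zq_z(x,y)-q_{Tz}(u_zx,s_zy)
$$
to $P_z$, up to multiples of $xy$ times the monomials of $q_z$. Terms with $l\lambda>k\sigma$ can therefore be removed by summing a geometric series over the past, and terms with $l\lambda<k\sigma$ by summing over the future. For fixed $k$, or fixed $l$, these series converge for all non-resonant terms at once. In this way we remove all non-resonant monomials $x^ly^j$ and $x^iy^k$, and then all the others up to any prescribed degree. We call the resulting charts {\em reduced}.

Put $A=\min(i\lambda,j\sigma)$. Let $p_z$ be the coefficient of $x^iy^j$ in $P_z$. In reduced charts it is zero unless $i\lambda=j\sigma$, and (\ref{nf}) gives
\begin{equation}\label{eqv}
\begin{aligned}
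u_z^i\varphi_{Tz}(Ta)&=\kappa_z\varphi_z(a)+p_zy(a)^j&&\hbox{if } i\lambda=A,\\
s_z^j\psi_{Tz}(Tb)&=\kappa_z\psi_z(b)+p_zx(b)^i&&\hbox{if } j\sigma=A.
\end{aligned}
\end{equation}
These formulas extend the templates to whole leaves. Define
$$
\Phi_z(a,b)={\bf 1}_{i\lambda=A}\,x(b)^i\varphi_z(a)-{\bf 1}_{j\sigma=A}\,y(a)^j\psi_z(b).
$$
Then $\Phi_{Tz}(Ta,Tb)=\kappa_z\Phi_z(a,b)$.

\begin{definition}
The measure $\nu$ is {\em twisted} if, in some reduced charts, for almost every $z$ the function $\Phi_z$ is not the sum of a function of $a$ and a function of $b$. It is {\em flat} if charts of order $(i,j)$, with both $i$ and $j$ arbitrarily large, can be obtained from those of Lemma~\ref{charts} by changes $t\mapsto t-q_z(x,y)$.
\end{definition}

\begin{proposition}\label{dich}
The measure $\nu$ is flat or twisted.
\end{proposition}

\begin{proof}
Suppose it is not twisted, and take reduced charts of order $(i,j)$. By ergodicity $\Phi_z$ splits as a sum for almost every $z$.

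If $j\sigma<i\lambda$, then $\psi_z$ is a constant. By (\ref{eqv}) a non-zero constant would grow exponentially along the orbit, contrary to recurrence. So $\psi_z=0$ and the order is $(i,j+1)$. The case $i\lambda<j\sigma$ is symmetric.

If $i\lambda=j\sigma$, then $\psi_z=\alpha_zx^i$ and $\varphi_z=\alpha_zy^j$ up to constants, which vanish for the same reason. By (\ref{eqv}), $\alpha_z$ has a tempered bound. The change $t\mapsto t-\alpha_zx^iy^j$ gives order $(i+1,j+1)$.

In every case an index realizing $A$ has increased. Reducing and repeating, we see that $\nu$ is flat.
\end{proof}

\section{\bf Invariant Surfaces of a Flat Measure}

The planes $t=0$ in charts of higher and higher order define an invariant family of formal surfaces. In the charts of Lemma~\ref{charts} we write them as $\Sigma_z=\{t=\Theta_z(x,y)\}$.

\begin{proposition}\label{conv}
If $\nu$ is flat, then $\Theta_z$ converges on a ball of tempered radius. For almost every $w$ near $z$ in $W^u(z)$ or in $W^s(z)$, the germ of $\Sigma_z$ at $w$ is $\Sigma_w$.
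\end{proposition}

\begin{proof}
Fix $d\ge2$ and take charts of order $(i,j)$ with $i,j>d$. Along $W^u(z)$, the plane $t=0$ has contact of order $d$ with almost every stable curve. By the identity theorem this property determines its $d$-jets along the leaf. Hence these jets depend only on the leaf, are invariant under $T$, and are compatible for different $d$.

Rescale the coordinates of Lemma~\ref{charts} by tempered factors. We can arrange that $T^{\pm1}$ are holomorphic with uniformly bounded derivatives on the unit polydisc, that $|u_z|\ge e^{\lambda/2}$ and $|s_z|\le e^{-\sigma/2}$, and that the $1$-jets have slope at most $1$ along the unit discs of both axes. Pushing forward from the past, we extend the $d$-jets holomorphically to the whole unit disc of the $x$-axis, for every $d$.

Let $\Theta_{kl}(x)$ be the Taylor coefficients of the jet at the point $x$, so that $\Theta_{kl}=\Theta_{0l}^{(k)}/k!$. Put
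$$
v(z,x)=\max_{2\le k+l\le d}\frac{\log^+|\Theta_{kl}(x)|}{k+l-1},\qquad L^u(z,r)=\max_{|x|\le r}v(z,x).
$$
The function $v(z,\cdot)$ is subharmonic. All constants below are independent of $d$.

A holomorphic change of coordinates with uniform bounds, which keeps the slope bounded, changes $v$ by at most a constant. Indeed, the jet is that of a polynomial graph of size $ce^{-v}$ with nearly constant slope. Its image contains a graph of size $c'e^{-v}$ with bounded slope, and Cauchy's estimates apply.

In particular $L^u(z,1/2)\le L^u(T^{-m}z,1/8)+C$ for a fixed $m$. Summing along orbits of $T^{-m}$, and using the ergodic theorem and recurrence, we get
\begin{equation}\label{growth}
\int\big(L^u(z,1/2)-L^u(z,1/8)\big)\,d\nu(z)\le C .
\end{equation}

Choose $z$ with law $\nu$, and then $w$ with the conditional law on $U_m(z)$, where now $m$ is large. Then $w$ has law $\nu$. By Lusin's theorem, with probability at least $0.99$ the change between the charts at $z$ and $w$ is close to the identity. In that case $|x_z(w)|\le1/8$ and
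$$
L^u(w,1/8)\le L^u(z,1/2)+C,\qquad v(z,x_z(w))\le v(w,0)+C .
$$
The conditional measures have positive local dimension. So after we discard another event of probability $0.01$, the conditional law of $x_z(w)$ has uniformly bounded logarithmic potential. The function $L^u(z,1/2)-v(z,\cdot)$ is non-negative and superharmonic on $|x|<1/2$. By the Riesz representation and Harnack's inequality, its integral against this law is at most a constant times its minimum on $|x|\le1/8$. That minimum is the integrand of (\ref{growth}). Markov's inequality now gives
$$
L^u(w,1/8)\le v(w,0)+C
$$
with probability at least $0.9$. The same holds for the quantity $L^s$ defined on the $y$-axis.

On the other hand, Cauchy's estimate on the $x$-axis gives
$$
|\Theta_{kl}(0)|\le8^k\exp\big((l-1)L^u(w,1/8)\big)\qquad(1\le l\le k,\ k+l\le d),
$$
and here $l-1\le(k+l-1)/2$. For $k\le l$ we use the $y$-axis. Coefficients with $kl=0$ vanish. Therefore
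$$
v(w,0)\le\tfrac12\max\big(L^u(w,1/8),L^s(w,1/8)\big)+\log8 .
$$
It follows that $v(w,0)\le C$ with probability at least $0.8$. Since $v$ increases with $d$, its limit $v_\infty(w)$ at the origin is finite on a set of positive measure. As $v_\infty\circ T\le v_\infty+C$, it is finite almost everywhere and $e^{v_\infty}$ is tempered. This proves convergence. The last assertion follows because the jets depend only on the leaf.
\end{proof}

An orbit may never return to the same surface, so we cannot look for a horseshoe inside one of them. Instead we modify orbits at random without changing their distribution at any single time.

\begin{theorem}\label{flat}
If $\nu$ is flat, then $T$ is Bohr chaotic.
\end{theorem}

\begin{proof}
Straighten $\Sigma_z$ and rescale, so that $T:\Sigma_z\to\Sigma_{Tz}$ is uniformly $C^1$-close to a hyperbolic linear map on the unit square. Let $\Lambda$ be a compact set of positive measure, without periodic points, on which these charts vary continuously.

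There are a constant $C$ and arbitrarily small $\rho$ with the following property. For a set of $z\in\Lambda$ of positive measure, sets of positive conditional measure of points $a\in S_0(z)\cap\Lambda$ and $b\in U_0(z)\cap\Lambda$ lie at distances between $\rho/C$ and $C\rho$ from $z$ along the leaves.

To see this, note that for large $C$, and for a set of $m$ of density close to $1$, half of the mass of $U_0(T^mz)$ lies in $1/C\le|x|\le C$. The sums of $\log|u|$ along the orbit have bounded increments and grow linearly. So these $m$ account for a set of scales $\rho=e^{-r}$, $r\in\mathbb N$, of lower density greater than $1/2$. The same holds on the stable side, and the two sets of scales meet infinitely often. Finally, the proportion of $\Lambda$ in $U_m(z)$ and in $S_{-m}(z)$ tends to $1$ for almost every $z\in\Lambda$.

Fix a small such $\rho$, and restrict $z$ to a ball of radius $\rho^2$ about some $z_*\in\Lambda$. Choose $z$ according to $\nu$, and $a,b$ independently according to the conditional measures. Let $\pi$ be the law of $(a,b)$ restricted to the event just described. Its mass $2\mathfrak m$ is positive and both its marginals are at most $\nu$. The average of $\pi$ and its transpose thus defines a Markov kernel which preserves $\nu$. This kernel jumps from $b$ to $a$ with total probability $\mathfrak m$, jumps from $a$ to $b$ with total probability $\mathfrak m$, and otherwise does nothing.

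Let ${\bf c}$ be a weight. Choose $w_0$ with law $\nu$ and put $w_n=T^nw_0$ for $n<0$. For $n\ge1$, obtain $w_n$ from $Tw_{n-1}$ by applying the kernel if $\re c_n>0$, and put $w_n=Tw_{n-1}$ otherwise. Every $w_n$ has law $\nu$.

By Proposition~\ref{conv}, the two ends of a jump have the same surface in a ball of fixed radius. The shadowing lemma for a sequence of uniformly hyperbolic plane maps therefore gives a random point $x$ with
$$
d(T^nx,w_n)\le C\rho\sum_{l\ {\rm a\ jump\ time}}e^{-\chi|n-l|},
$$
where $\chi>0$ is fixed. Given $m_0$, take $\rho$ so small that the ball of radius $C'\rho$ about $z_*$, with $C'$ large and fixed, is disjoint from its images under $T^l$ for $0<|l|\le2m_0$. Then jumps are more than $2m_0$ apart. At a jump time $n$, the point $T^nx$ is within $C\rho e^{-\chi m_0}$ of the intersection of the local curves $W^u(Tw_{n-1})$ and $W^s(w_n)$. For a jump from $b$ to $a$ this intersection is $z$. For a jump from $a$ to $b$ it is at distance at least $\rho/C$ from $z$, after enlarging $C$.

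Let $f$ equal $1$ within distance $c\rho$ of $z_*$ and vanish beyond distance $2c\rho$, with Lipschitz constant $O(1/\rho)$, where $c$ is small and fixed. Then $f(T^nx)-f(w_n)$ is $1$ at a jump of the first kind and $0$ at a jump of the second kind. It is $0$ at all other times within $m_0$ of a jump. At the remaining times we use the shadowing estimate. This gives, uniformly in $n$,
$$
\E f(T^nx)-\int f\,d\nu=\mathfrak m\big({\bf 1}_{\re c_n>0}+O(e^{-\chi m_0})\big).
$$
For large $m_0$, (\ref{pos}) shows that the expectations of the uniformly bounded random variables
$$
\re\frac1N\sum_{n=1}^Nc_n\Big(f(T^nx)-\int f\,d\nu\Big)
$$
have a positive upper limit. By Fatou's lemma the variables themselves have a positive upper limit for some $x$.
\end{proof}

\section{\bf An Uncertainty Principle for a Twisted Measure}

In this section and the next, $\nu$ is twisted, and $(i,j)$, $A$, $\Phi$ are as in the definition. The letter $n$ denotes a large parameter, all times are $O(n)$, integer parts are omitted, and
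$$
R=e^{-An},\qquad e(r)=e^{2\pi\sqrt{-1}\,r}.
$$
We shall use finitely many limits that hold almost everywhere: the temperedness of certain functions, Oseledets' theorem, and the ergodic theorem for certain sets and for $-\log\nu(U_1(z)|U_0(z))$. A {\em regular set} $\Omega$ is a set on which these limits are uniform. By Egorov's theorem it can have measure arbitrarily close to $1$. Along orbits starting in $\Omega$, tempered quantities are $e^{o(n)}$ and ergodic sums have errors $o(n)$. This applies to the size of $U_0(z)$ in the coordinate $x_z$, which is tempered because $U_0(Tz)\subset TU_0(z)$.

Let $V_z^u$ be the space of functions on $W^u(z)$ spanned by $1,x,\dots,x^i$, together with $\psi_z$ if $j\sigma=A$. Define $V_z^s$ symmetrically. These spaces are invariant under $T$, and $\Phi_z\in V_z^s\otimes V_z^u$. The next lemma holds for both.

\begin{lemma}\label{V}
The space $V^u_z$ depends only on the leaf. There are measurable norms $|\cdot|_z$ on $V_z^u$ modulo constants, and $0<\chi_1<\chi_2$, such that
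$$
e^{-\chi_2}|g|_z\le|g\circ T^{-1}|_{Tz}\le e^{-\chi_1}|g|_z .
$$
Given $\eta,\epsilon>0$, there are $C,\tau>0$ and a set $\G$ with $\nu(\G)>1-\eta$ such that, for $w\in\G$ and non-constant $g\in V_w^u$:
\begin{enumerate}
\item $|g|_{w'}\le C|g|_w$ and $|g(w')-g(w)|\le C|g|_w$ for $w'\in\G\cap U_0(w)$;
\item $|g-g(w)|\le C|g|_w$ on at least half of the mass of $U_0(w)$;
\item for every $r\in\mathbb R$, the set $\{|g-r|\le2\tau|g|_w\}$ has conditional measure at most $\epsilon$ in $U_0(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in W^u(z)$ and suppose $j\sigma=A$. Along the leaf, the charts at $z$ and $w$ have the same tangent plane to $y=0$, and their planes $t=0$ agree to order $j-1$. So, after moving far enough into the past,
$$
\psi_z=\gamma_1(x)\gamma_2(x)^{-j}\psi_w+g(x)
$$
with $g$ analytic, where $\gamma_1,\gamma_2$ are the diagonal entries of the normal derivative of the change of charts. Go back $m$ more steps, where the change of charts has bounds $e^{o(m)}$. The multipliers in (\ref{nf}) are constant along the axis, so the logarithmic derivatives of $\gamma_1,\gamma_2$ are $O(e^{-\lambda m+o(m)})$. Hence they vanish. Then (\ref{eqv}) gives $g^{(i+1)}=O(e^{(j\sigma-(i+1)\lambda)m+o(m)})$, so $g$ is a polynomial of degree at most $i$. This proves the first assertion.

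Modulo constants, take the basis $x,\dots,x^i,\psi_z$, omitting $\psi_z$ if it is absent or redundant. The map $g\mapsto g\circ T^{-1}$ is triangular, with diagonal exponents $-\lambda,\dots,-i\lambda,-j\sigma$ and at most one off-diagonal entry, which has a tempered bound. Rescaling the basis by tempered factors gives the norms.

The dimension of the restriction of $V^u_z$ to $U_0(z)$ is monotone along orbits, and hence constant. So restriction is injective. By compactness there is $c(z)>0$ such that no non-constant $g$ is constant on a proportion $1-c(z)$ of $U_0(z)$.

It follows that a non-constant $g$ has no level set of positive measure. Otherwise, at almost every point $w$ of that set, its proportion in $U_m(w)$ would tend to $1$, whereas $c(T^mw)$ does not tend to $0$. Compactness now gives (3) for some $\tau=\tau(w)>0$.

For (1) and (2), choose a measurable basis on each atom. Keep the points at which the basis functions are bounded, the norm is comparable with the coefficient norm, and the basis functions are bounded on half of the atom.
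\end{proof}

\begin{proposition}\label{fup}
There are $\vartheta,D_0,C>0$ such that the following holds for every $\delta>0$, every regular set $\Omega$ and all large $n$. Let $z\in\Omega$ and let $p$ be a time. Let $\alpha$ and $\beta$ be measures of mass at most $1$ on $\Omega\cap S_p(z)$ and $\Omega\cap U_{p+n}(z)$, absolutely continuous with respect to the conditional measures. Suppose that
$$
\alpha(I)\le e^{\delta n}\nu(I|S_p(z)),\qquad\beta(J)\le e^{\delta n}\nu(J|U_{p+n}(z))
$$
for all atoms $I$ of $S_{p-D_0n}$ and $J$ of $U_{p+n+D_0n}$. Then, whenever $|v_1|,|v_2|\le1$ and $|\xi|R\le e^{2n}$,
$$
\Big|\iint v_1(a)v_2(b)\,e\big(\xi\Phi_{T^pz}(T^pa,T^pb)\big)\,d\alpha\,d\beta\Big|\le e^{C\delta n}(1+|\xi|R)^{-\vartheta}.
$$
\end{proposition}

\begin{proof}
Choose $\eta$ small in terms of $\chi_1/\chi_2$, then $\epsilon$ small, then $\G,C,\tau$ from Lemma~\ref{V}, and finally a large integer $K$. Write $\Psi(a,b)$ for the phase $\xi\Phi$, and put
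$$
\Lambda=\log(|\xi|R),\qquad m=\lceil3\Lambda/(\chi_1K)\rceil,\qquad m'=\lfloor\Lambda/(4\chi_2K)\rfloor .
$$
We may assume $\Lambda\ge\chi_1K\delta n$, since otherwise the estimate is trivial. Then $e^{\delta n}\le2^m$. We take $D_0=7/\chi_1$.

{\em Step 1: trees.} Given a residue $0\le r<K$, call a level $0\le l<m$ {\em good} for $b$ if $T^{p+n+r+lK}b\in\G$. Every $b\in\Omega$ has a residue for which at most $2\eta m$ levels are not good. Divide the points $b$ into at most $K2^m$ classes according to this residue and the set of good levels.

Fix a class. The atoms of $U_{p+n+r+lK}$ which meet it, for good $l$, are the nodes of a tree. Each node $J$ receives a point $b_J$ of the class, and the norm $|\cdot|_J$ of that point at that time. Let $\bar\beta$ be the normalization of a part of $\beta$ which lies in the class and has mass at least $4^{-m}$. Call a node $J$ with children {\em concentrated} if
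$$
\bar\beta\big(|g-r'|\le\tau|g|_J\ \big|\ J\big)>1/2
$$
for some non-constant $g\in V^u$ and some real $r'$.

By Lemma~\ref{V}(2), on half of the $\nu$-mass of each child meeting this set we have $|g-r'|\le2\tau|g|_J$, since $K$ is large. By Lemma~\ref{V}(3), these children have total $\nu(\cdot|J)$-measure at most $2\epsilon$. So the relative entropy of $\bar\beta(\cdot|J)$ with respect to $\nu(\cdot|J)$, on the children of a concentrated node, is at least $\frac12\log\frac1{2\epsilon}-\log2$. On the whole tree the relative entropy is at most $m\log8$. By the chain rule, if $\epsilon$ is small, the set $B^*$ of points lying in at most $\eta m$ concentrated nodes has $\bar\beta(B^*)\ge1/2$.

Remove $B^*$ and repeat, until the mass left in the class is below $4^{-m}$. Thus $\beta$ is a combination of measures $\bar\beta|_{B^*}$, with coefficients of sum at most $2$, plus a remainder of mass at most $K2^{-m}$. Treat $\alpha$ in the same way, with the times $p-r-lK$. It is enough to prove the bound $e^{-c\Lambda}$ for one pair $\bar\alpha|_{A^*}$, $\bar\beta|_{B^*}$. We cut the second tree at level $m'$.

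For nodes $I,J$ of the two trees, let $s(I,J)$ be the injective tensor norm of $\Psi$, modulo functions of one variable. By Lemma~\ref{V}(1), for points of the classes in $I$ and $J$,
\begin{equation}\label{cross}
|\Psi(a,b)-\Psi(a',b)-\Psi(a,b')+\Psi(a',b')|\le C_0s(I,J),\qquad C_0=C^4 .
\end{equation}
Passing to a child $\ell$ levels down multiplies $s$ by a factor between $e^{-2\chi_2K\ell}$ and $e^{-\chi_1K\ell/2}$.

The norm of $\Phi_z$ is non-zero because $\nu$ is twisted, and it is tempered. The functions of $b$ occurring in $\Phi_z$ span an invariant bundle whose only exponent is $-A$. So, in the norms of $z$ at the times $p$ and $p+n$, the norm of $\Psi$ is $e^{\Lambda+o(n)}$. The same holds in the norms of $a$ and $b$, because each of them visits $\G$ simultaneously with $z$ within $o(n)$ steps.

We may therefore define $I(a,J)$ to be the first node containing $a$ with $s(I,J)\le s_1:=1/(10C_0)$. It is neither the first nor the last node of its branch. It can only become larger when $J$ becomes smaller. Call a node $I$ {\em usable} if it is not concentrated and its parent is one level above it. If $I=I(a,J)$ is usable, then $s(I,J)\ge s_0:=s_1e^{-2\chi_2K}$.

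{\em Step 2: the gain at one pair of nodes.} Put
$$
F_J(a)=\frac1{\bar\beta(J)}\int_{J\cap B^*}v_2(b)\,e\big(\Psi(a,b)-\Psi(a,b_J)\big)\,d\bar\beta(b).
$$
Let $\E_c$ denote the $\bar\beta$-average over the children $c$ of $J$. Then $F_J=\E_cX_c$, where $X_c(a)=e(\Psi(a,b_c)-\Psi(a,b_J))F_c(a)$. Set $Q_J=\bar\beta(B^*|J)$ at terminal nodes, and elsewhere
$$
Q'_J=\E_cQ_c,\qquad Q_J=\tfrac12\big(|F_J|^2+Q'_J\big).
$$
By induction $|F_J|^2\le Q_J\le Q'_J\le2Q_J$. Also, for $a,a'\in I$,
\begin{equation}\label{lip}
|F_J(a)-F_J(a')|\le20C_0s(I,J)\,Q_J(a)^{1/2}.
\end{equation}
Indeed, at terminal nodes this follows from (\ref{cross}). At other nodes, (\ref{cross}) and the induction hypothesis bound the left side by $C_0s(I,J)(2\pi+20e^{-\chi_1K/2})Q'_J(a)^{1/2}$.

Suppose that $J$ is neither terminal nor concentrated, and that $I=I(a,J)$ is usable. We claim that
\begin{equation}\label{gain}
\int_IQ_J\,d\bar\alpha\le e^{-c_0}\int_IQ'_J\,d\bar\alpha,\qquad c_0=\tau^4s_0^2/90 .
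\end{equation}
Write $s=s(I,J)$ and $\varsigma=\tau^2s\le1$, and fix any $a\in I$. Some functional of norm one in the variable $b$ turns $\Psi$ into a function of $a$ of norm $s$. Since $I$ is not concentrated, for at least half of the $a'\in I$ the function $\Psi(a',\cdot)-\Psi(a,\cdot)$ has norm at least $\tau s$.

For such $a'$, let $\Delta_c$ be the increment of this function from $b_J$ to $b_c$. Then $|\Delta_c|\le1/10$. Since $J$ is not concentrated and $K$ is large, $\Delta_c$ differs from any given constant by at least $\varsigma/2$ with probability at least $1/2$. So $e(\Delta_c)$ has standard deviation at least $\varsigma$.

By (\ref{lip}) for the children, $X_c(a')-e(\Delta_c)X_c(a)$ has $L^2$ norm at most $\frac13\varsigma Q'_J(a)^{1/2}$. The variance of $X_c$ is at most $Y:=Q'_J-|F_J|^2$. The triangle inequality for standard deviations gives
$$
\varsigma|F_J(a)|\le Y(a')^{1/2}+Y(a)^{1/2}+\tfrac13\varsigma Q'_J(a)^{1/2}.
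$$
As $(Q_J')^{1/2}\le|F_J|+Y^{1/2}$, we get $\varsigma^2Q'_J(a)\le\frac{45}4(Y(a)+Y(a'))$. Averaging over $a$ and $a'$ gives $\varsigma^2\int_IQ'_J\le45\int_IY$. Since $Q_J=Q'_J-Y/2$, this proves (\ref{gain}).

{\em Step 3: adding the gains.} Let $N(a,J)$ be the largest number of nodes $J'$, on a descending chain starting at $J$, for which $I(a,J')$ is not usable. It depends on $a$ only through $I(a,J)$. Put
$$
Z(J)=\int Q_J(a)e^{-c_0N(a,J)}\,d\bar\alpha(a).
$$
Always $Z(J)\le\E_cZ(c)$. If $J$ is not concentrated, then $Z(J)\le e^{-c_0}\E_cZ(c)$. On usable nodes this follows from (\ref{gain}), and on the others from $N(a,J)\ge N(a,c)+1$. At terminal nodes $Z(J)\le\bar\beta(B^*|J)$. Hence the average of $Z$ over the top nodes is at most $\exp(-c_0(m'-3\eta m-1))$.

A node lying $\ell$ levels below its parent can equal $I(a,J')$ for at most $1+4\ell\chi_2/\chi_1$ nodes $J'$ of a chain. Thus $N(a,J)\le25\eta m\chi_2/\chi_1$ for $a\in A^*$. For small $\eta$ we conclude that the average of $\int_{A^*}|F_J|^2d\bar\alpha$ over the top nodes is at most $e^{-c_0m'/2}$. The Cauchy--Schwarz inequality completes the proof.
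\end{proof}

\section{\bf Steering in the Neutral Direction}

We first describe how a curve is carried along regular orbits and passed from one to another. Write $\kappa_w[m,m']$ for the product of $\kappa_{T^lw}$ over $m\le l<m'$.

There is $\zeta>0$ with the following property. If $w,w'\in\Omega$ and $d(T^mw,T^mw')\le e^{-rn}$, with $r>0$ fixed, then the frames at these two points differ by at most $e^{-\zeta rn+o(n)}$. Indeed, for $l=crn$ with $c$ small, the derivatives of $T^{\pm l}$ at the two points differ by at most $e^{-rn/2}$. Comparing growth rates shows that the Oseledets lines are close, and our choice of orientation takes care of the signs.

Fix a small $\theta>0$, a large $D\ge D_0$, and charts reduced to a high degree. Then fix a small $\epsilon_0>0$. All of these depend only on $T$ and $\nu$. Two further constants $0<\gamma\ll\delta\ll\epsilon_0$ will be chosen later. We write $X\lesssim Y$ for $|X|\le e^{C\delta n}Y$, with $C$ independent of $\delta$. We call $X$ {\em negligible} if $X\lesssim Re^{-\epsilon_0n}$.

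\begin{definition}
A curve {\em follows} $w$ at time $m$ if, in the chart at $T^mw$, it is a graph $(y(x),t(x))$ over $|x|\le e^{-\gamma n/2+o(n)}$ with $C^1$ norm at most $e^{-\gamma n/2+o(n)}$. Its {\em offset} is $t(0)$. A curve is {\em $\rho$-close} to a point if, in the chart at that point, it is a graph over $|x|\le\rho$ with $C^1$ norm at most $\rho$.
\end{definition}

\begin{lemma}\label{geo}
Let $w,w',a,z,b\in\Omega$. The formulas for offsets below hold up to negligible errors.
\begin{enumerate}
\item Let $\Gamma$ follow $w$ at time $m$ with offset $v\lesssim R$. At time $m'\ge m$ its image contains a curve following $w$ with offset $\kappa_w[m,m']v$. This curve contains every point of the image whose orbit has stayed within $3e^{-\gamma n}$ of that of $w$. If $m'\ge m+Dn$, its $C^1$ norm is at most $e^{o(n)}|v|+R^2$. For such $m'$, a curve with this offset and norm also exists if $\Gamma$ is only $\rho$-close to $T^mw$, where $R^2\le\rho\le R$.
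\item Let $\Gamma$ follow $w$ at time $m$ with $C^1$ norm $\lesssim R$. Suppose that $T^mw$ and $T^mw'$ are at distance $\lesssim R$ from a point $q\in T^m\Omega$, with third coordinate function $t_q$. Then $\Gamma$ follows $w'$, and its {\em height}, defined as the offset plus $t_q(T^mw)$, is the same for $w$ and for $w'$.
\item Let $a\in S_p(z)$, $b\in U_{p+n}(z)$, $p_1=p+\theta n$ and $p_2=p+(1-\theta)n$. Let $\Gamma$ follow $a$ at time $p_1$ with $C^1$ norm $\lesssim R$ and offset $v$. Then the curve given by {\rm(1)} at time $p_2$ follows $b$ with offset
$$
\kappa_z[p_1,p_2]v+\kappa_z[p,p_2]\,\Phi_{T^pz}(T^pa,T^pb).
$$
The second term is at most $Re^{o(n)}$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After rescaling the coordinates by factors $e^{o(n)}$, the multipliers have constant moduli $e^\lambda,e^{-\sigma},1$. The nonlinear terms are exponentially small in $C^1$ on the domain considered, so the usual graph transform applies. By (\ref{nf}), one step sends $t(0)$ to $\kappa t(0)+O(t(0)^2)$, and $y(0)$ to $sy(0)+O(y(0)^2+t(0)^2)$. It contracts the slope, up to an error $O(|y(0)|+|t(0)|)$. The assertions follow.

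(2) The frames involved differ by $\lesssim R^\zeta$. So in a ball of radius $\lesssim R$ the changes of charts are translations up to errors $\lesssim R^{1+\zeta}+R^2$.

(3) Take $p=0$. Let $X_m$ and $Y_m$ be the coordinates of $T^mb$ and $T^ma$ on the axes at $T^mz$, and let $\psi_m,\varphi_m$ be the values of the templates. Then
$$
|X_m|\le e^{-\lambda(n-m)+o(n)},\qquad|Y_m|\le e^{-\sigma m+o(n)} .
$$
The templates are at most $e^{o(n)}$ as long as $m/n$ stays away from $0$ and $1$. If $i\lambda=A$, then (\ref{eqv}), started at a time which is an arbitrarily small multiple of $n$, gives $|\varphi_m|\le e^{-Am+o(n)}$ on $[p_1,p_2]$. If $j\sigma=A$, then similarly $|\psi_m|\le e^{-A(n-m)+o(n)}$. This proves the last assertion.

At time $p_2$ the three points are much closer to each other than the length of the curve, so the curve follows $b$. Let $v'$ be its offset. Let $(x_m,y_m,t_m)$, $p_1\le m\le p_2$, be the orbit of the point defining $v'$, in the charts along $z$. These coordinates are exponentially small, at a rate depending only on $\theta$. Since the frames are close, we have the boundary conditions
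\begin{align*}
t_{p_1}-v-\varphi_{p_1}x_{p_1}^i&\lesssim|x_{p_1}|^{i+1}+Re^{-\epsilon_0n},&
y_{p_1}-Y_{p_1}&\lesssim e^{-\lambda(1-\theta)n}+R,\\
t_{p_2}-v'-\psi_{p_2}y_{p_2}^j&\lesssim|y_{p_2}|^{j+1}+|v'|e^{-\epsilon_0n},&
x_{p_2}-X_{p_2}&\lesssim|y_{p_2}|+|t_{p_2}|,
\end{align*}
and also $x_{p_2}\lesssim e^{-\lambda\theta n}$.

Put $t_*=\max|t_m|$. Solving the first equation of (\ref{nf}) backward and the second forward gives
$$
x_m\lesssim e^{-\lambda(n-m)}+t_*^2,\qquad y_m\lesssim e^{-\sigma m}+t_*^2 .
$$
Every monomial of $P$ has high degree or is resonant. A resonant monomial $x^ly^k$ has $l\lambda>A$, except for $x^iy^j$ when $i\lambda=j\sigma$. So the third equation gives $t_*\lesssim R+t_*^2$, whence $t_*\lesssim R$. Returning to the first two equations, we get
$$
x_m-X_m\lesssim e^{-\lambda(n-m)-\epsilon_0n}+R^2,\qquad y_m-Y_m\lesssim e^{-\sigma m-\epsilon_0n}+R^2 .
$$
Thus, up to negligible errors, $t_{m+1}=\kappa_{T^mz}t_m+p_{T^mz}X_m^iY_m^j$. By (\ref{eqv}), the sequence ${\bf 1}_{i\lambda=A}X_m^i\varphi_m$ satisfies this recursion exactly. Since $\theta$ is small, the boundary conditions become
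$$
t_{p_1}=v+{\bf 1}_{i\lambda=A}X^i_{p_1}\varphi_{p_1},\qquad t_{p_2}=v'+{\bf 1}_{j\sigma=A}Y^j_{p_2}\psi_{p_2},
$$
again up to negligible errors. The formula for $v'$ follows.
\end{proof}

By Proposition~\ref{fup}, a sum of several offsets of the kind in (3) has an almost smooth distribution. The difficulty is that its support might not surround the value we need. We overcome this by showing that typical orbits of $\nu$ are themselves produced by such passages, with a probability that is not too small.

\begin{proposition}\label{steer}
There are $\epsilon_1,\epsilon_2>0$ and an integer $B$ with the following property. Put $\rho_n=e^{-(A+\epsilon_1)n}$ and $n^+=\lceil(1+\epsilon_2)n\rceil$. For every $C'$, almost every $w$, all large $n$ and all $0\le m\le C'n$, if a curve $\Gamma$ is $\rho_n$-close to $T^mw$, then $T^{Bn}\Gamma$ contains a curve which is $\rho_{n^+}$-close to $T^{m+Bn}w$.
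\end{proposition}

\begin{proof}
Put $\epsilon_1=\epsilon_0/4$. Choose in turn an integer $k\ge3/\vartheta$, a small $\delta$, a large integer $L$, a small $\gamma$, and a regular set $\Omega$. Constants $C$ in exponents may depend on $k$, but not on $\delta$ or $L$. For fixed $n$ and $m$, we prove the assertion for all $w\in\Omega$ outside a set of measure $O(e^{-\sqrt n})$. The Borel--Cantelli lemma then gives the proposition.

Put $N=2LDn$ and $\tau_r=m+Dn+rN$ for $0\le r\le k$. We call the intervals $[\tau,\tau']=[\tau_{r-1},\tau_r]$ {\em blocks}.

{\em Step 1: labels.} For each of the boundedly many time intervals $I=[l,l']$ used below, all of length at least $n$, there is a {\em label} on $\Omega$ with three properties. It takes at most $e^{h|I|+\delta n}$ values. It is constant on the atoms of $U_{l'+\delta n}$. Orbits with the same label stay within $e^{-\gamma n}$ of each other during $I$.

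Indeed, by (F2), for every $\delta'>0$ there are $r>0$ and a set of positive measure which, for all large $N'$, is covered by $e^{(h+\delta')N'}$ sets $B(\cdot,N',2e^{-rN'})$. An orbit starting in $\Omega$ visits this set within $o(n)$ steps before time $l$. Record the time of the visit and a member of the cover. Then give each atom of $U_{l'+\delta n}$ one of the values that occur on it. This is harmless, since points of $\Omega$ in one atom are within $e^{-\lambda\delta n+o(n)}$ up to time $l'$.

Conversely, suppose that $w,w'\in\Omega$ lie in one atom of $U_l$, and stay within $e^{-\gamma n}$ during $[l-\delta n,l']$. Their distance along the leaf is exponentially small at the beginning, so it remains so throughout. Within $o(n)$ steps before $l'$, the orbit of $w$ passes a point whose atom of $U_0$ contains a ball of fixed radius about it. Hence $w'\in U_{l'-o(n)}(w)$. By (F1),
\begin{equation}\label{upper}
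\nu\big(\hbox{all such }w'\ \big|\ U_l(w)\big)\le e^{-h(l'-l)+o(n)} .
\end{equation}

At each time $\tau=\tau_r$, choose a maximal $R$-separated subset of $T^\tau\Omega$. The {\em state} $q_\tau(w)$ consists of a point of this net within $2R$ of $T^\tau w$, together with the label of $w$ on $[\tau,\tau+Dn]$. We take it to be constant on the atoms of $U_{\tau+Dn+\delta n}$. Heights at a state $q$ are measured by the coordinate $t_q$ at its net point.

{\em Step 2: positions.} Fix a block. Let $\mathcal E(w)$ consist of $q_\tau(w)$, $q_{\tau'}(w)$, and $\kappa_w[\tau,\tau']$ rounded to relative precision $e^{-n}$. Give $\mathcal E$ one extra value outside $\Omega$. It takes at most $e^{C_1n}$ values, where $C_1$ does not depend on $L$.

A {\em position} is a time $p=\tau+2lDn$ with $1\le l<L$. Let $\Omega_p$ be the set of $w\in\Omega$ such that
\begin{equation}\label{free}
\frac{\nu(\mathcal E=\mathcal E(w)\,|\,S_{p-2Dn}(w))}{\nu(\mathcal E=\mathcal E(w)\,|\,S_p(w))}\le e^{\delta n},\qquad
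\frac{\nu(\mathcal E=\mathcal E(w)\,|\,U_{p+n+2Dn}(w))}{\nu(\mathcal E=\mathcal E(w)\,|\,U_{p+n}(w))}\le e^{\delta n}.
\end{equation}
By Markov's inequality, outside a set of measure $O(e^{-\sqrt n})$ all these conditional probabilities are at least $e^{-(C_1+1)n}$, and all these ratios are at least $e^{-\sqrt n}$. The ratios telescope. So each inequality in (\ref{free}) fails for at most $(C_1+2)/\delta$ positions. If $L$ is large, every remaining $w$ lies in some $\Omega_p$.

{\em Step 3: random runs.} A {\em move} from a state $q$ at time $\tau$ consists of the following random choices. Choose a position $p$ uniformly, and then
$$
a\sim\nu(\cdot\,|\,q_\tau=q),\qquad z\sim\nu(\cdot\,|\,S_p(a)),\qquad b\sim\nu(\cdot\,|\,U_{p+n}(z)).
$$
The new state $q'$ has the label of $q_{\tau'}(b)$. Its net point is chosen uniformly among the $O(e^{3\delta n})$ net points within $Re^{\delta n}$ of that of $q_{\tau'}(b)$. The move is {\em valid} if $a,z,b\in\Omega_p$. A {\em run} consists of $k$ successive moves, one for each block. It is abandoned if some choice is undefined, and it is valid if all its moves are valid. Its {\em record} is the list of the data $(p,z,\mathcal E(a),\mathcal E(b),q')$ of its moves.

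A valid move steers a curve as in Lemma~\ref{geo}: the curve follows $a$ until time $p_2$, and then follows $b$. The orbits of $a$ and $z$ are exponentially close after $p_1$, and those of $b$ and $z$ are exponentially close before $p_2$. So the record determines $\kappa_a[\tau,p_1]$ and $\kappa_b[p_2,\tau']$ to relative precision $e^{-\epsilon_0n}$. Consequently, up to a negligible error, a valid run turns an initial height $H_0\lesssim R$ into
\begin{equation}\label{height}
H=K_0H_0+\sum_{r=1}^k\big(K_r\Phi_r(a_r,b_r)+f_r(a_r)+g_r(b_r)\big).
\end{equation}
Here $\Phi_r$ is the function in Lemma~\ref{geo}(3) for the $r$-th move. The numbers $K_r=\pm e^{o(n)}$ and the functions $\Phi_r,f_r,g_r$ depend only on the record.

Given the record, the points $a_r,b_r$ are independent. Their laws are the conditional measures on $S_p(z)$ and $U_{p+n}(z)$, conditioned further on a value of $\mathcal E$. By Bayes' formula and (\ref{free}), the restrictions of these laws to $\Omega_p$ satisfy the hypothesis of Proposition~\ref{fup}. Therefore
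\begin{equation}\label{decay}
\big|\E\big({\bf 1}_{\rm valid}\,e(\xi H)\ \big|\ {\rm record}\big)\big|\lesssim(1+|\xi|R)^{-3}\qquad(|\xi|R\le e^n).
\end{equation}

{\em Step 4: typical orbits come from runs.} Fix a block and a position $p$. Let $Y^-$ be the label on $[\tau+Dn,p+n-\delta n]$. Let $Y^+$ be the pair of labels on $[p+n-\delta n,\tau']$ and $[\tau',\tau'+Dn]$. Let $N^-$ and $N^+$ be the bounds of Step 1 for their numbers of values. Then $N^-N^+=e^{hN+3\delta n}$.

Call a triple $(q,y^-,y^+)$ {\em light} if a move from $q$ with position $p$ has probability less than $e^{-hN-C_2\delta n}$ of being valid with $Y^-(a)=y^-$ and $Y^+(b)=y^+$. We claim that, for a suitable $C_2$, the points of $\Omega_p$ whose own triple $(q_\tau,Y^-,Y^+)$ is light have measure $O(e^{-\delta n})$. Put
\begin{align*}
g_0(a,y)&={\bf 1}_{\Omega_p}(a)\,\nu\big(\Omega_p\cap\{Y^+=y\}\ \big|\ U_{p+n}(a)\big),\\
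g(a,y)&=\int g_0(z,y)\,d\nu(z\,|\,S_p(a)).
\end{align*}
The probability in the definition of a light triple, multiplied by $\nu(q_\tau=q)$, is the integral of $g(\cdot,y^+)$ over $\Omega_p\cap\{q_\tau=q,\ Y^-=y^-\}$.

Consider the measure $g_0(a,y)\,d\nu(a)$ on pairs $(a,y)$. Since $g$ is a conditional expectation of $g_0$, the set where $g<e^{-3\delta n}/N^+$ has mass at most $e^{-3\delta n}$. Elsewhere $g_0\lesssim g$, because $g_0\lesssim1/N^+$ by (\ref{upper}). So, for large $C_2$, the pairs for which $(q_\tau(a),Y^-(a),y)$ is light have mass at most $2e^{-3\delta n}$.

Now $q_\tau$ and $Y^-$ are constant on the atoms of $U_{p+n}$. Hence this mass equals the integral of $\nu(\Omega_p|U_{p+n}(w))$ over those $w\in\Omega_p$ whose triple is light. The integrand is at least $e^{-\delta n}$, except on a subset of $\Omega_p$ of measure at most $e^{-\delta n}$. The claim follows.

Suppose that a valid move has the same triple as $w\in\Omega_p$. Steer the unstable curve of $T^\tau w$ by this move. The orbit of $w$ stays within $3e^{-\gamma n}$ of that of $a$ until time $p_2$, and then of that of $b$ until time $\tau'+Dn$. So it remains on the steered curve. At time $\tau'$ this curve has $C^1$ norm at most $Re^{o(n)}$ in the chart of $b$. The $x$-coordinate of $T^{\tau'}w$ is at most $R$, since this point stays close for $Dn$ further steps. So the net point of $q_{\tau'}(w)$ is among those allowed for $q'$. If it is chosen, the final height is $t_{q'}(T^{\tau'}w)$ up to a negligible error, because the curve is the unstable curve of $T^{\tau'}w$.

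Call $w$ {\em typical} if, in every block, it lies in some $\Omega_p$ and its triple for the first such $p$ is not light. The other points of $\Omega$ have measure $O(e^{-\sqrt n})$. The {\em itinerary} of a typical point is the list of its positions, labels and states. A valid run has an itinerary too, formed with $Y^-(a)$ and $Y^+(b)$.

Fix an atom $U$ of $U_{\tau_0+Dn+\delta n}$. It determines the initial state $q_0$. It also determines a number $H_0$ within $R^2$ of $t_{q_0}(T^{\tau_0}w)$ for all $w\in U\cap\Omega$. Let $\Pr_U$ be the law of a run from $q_0$, and define $H$ by (\ref{height}). The itinerary of any typical $w\in U$ has $\Pr_U$-probability at least $e^{-hkN-C\delta n}$. By (\ref{upper}), it has $\nu(\cdot|U)$-measure at most $e^{-hkN+C\delta n}$.

Put $\omega=Re^{-3\epsilon_1n}$. Summing over itineraries, we obtain, for every final state $q$ and every interval $J$,
\begin{equation}\label{dom}
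\begin{split}
\nu\big(w\hbox{ typical},\ &q_{\tau_k}(w)=q,\ t_q(T^{\tau_k}w)\in J\ \big|\ U\big)\\
&\lesssim\Pr_U\big(\hbox{valid},\ q_k=q,\ \operatorname{dist}(H,J)\le\omega\big).
\end{split}
\end{equation}

{\em Step 5: smoothing.} Divide the line into intervals $J$ of length $\omega$. For each $q$, at most $e^{o(n)}R/\omega$ of them occur on the left of (\ref{dom}). Discard the points $w$ for which the left side is less than $e^{-2\delta n}(\omega/R)\Pr_U(q_k=q)$. They have measure at most $e^{-\delta n}$.

Let $w$ be a remaining typical point, with final state $q$, and put $t_w=t_q(T^{\tau_k}w)$. By (\ref{dom}) there is a record ending at $q$ for which
$$
\Pr_U\big(\hbox{valid},\ |H-t_w|\le2\omega\ \big|\ {\rm record}\big)\ge e^{-C\delta n}\omega/R .
$$
Let $\phi\ge0$ be smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Put
$$
G(s)=\frac R\omega\,\E\Big({\bf 1}_{\rm valid}\,\phi\Big(\frac{H-s}\omega\Big)\ \Big|\ {\rm record}\Big).
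$$
Then $G(t_w)\ge e^{-C\delta n}$. By Fourier inversion, (\ref{decay}) and the rapid decay of $\hat\phi$,
$$
G'(s)\lesssim R\int|\xi|(1+|\xi|R)^{-3}\,d\xi\lesssim R^{-1}.
$$
Hence $G(s)>0$ whenever $|s-t_w|\le Re^{-C\delta n}$, with a larger $C$. We choose $\delta$ so that $C\delta<\epsilon_1$.

Now let $\Gamma$ be $\rho_n$-close to $T^mw$. At time $\tau_0$ it gives a curve of height $H_0+v$, where $|v|\le Re^{-\epsilon_1n+o(n)}$. Since $G(t_w-K_0v)>0$, some valid run with the chosen record has $|H+K_0v-t_w|\le3\omega$. Steer the curve by this run. At time $\tau_k$ it follows $w$ with offset at most $4\omega$. After $Dn$ further steps its $C^1$ norm is at most $e^{-(A+2\epsilon_1)n}$. This proves the assertion with $B=2D+2kLD$ and a small $\epsilon_2$.
\end{proof}

To turn this into a marker we need to know that a typical orbit does not come back too close to itself.

\begin{lemma}\label{sep}
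Let $c>0$. For almost every $z$ and all large $N$, the points $T^lz$, $0\le l\le N$, are more than $e^{-cN}$ apart.
\end{lemma}

\begin{proof}
Fix $l<l'\le N$ and suppose that $d(T^lz,T^{l'}z)\le e^{-cN}$. For a small $c'>0$, the orbit of $z$ up to time $l'+c'N$ is then determined, within $Ne^{-cN/2}$, by its part up to time $l'$. Restrict $z$ to a set where the first estimate of (F2) is uniform, with a small radius $r$ and error $\delta$. The points in question are covered by $O(e^{(h+\delta)l'})$ sets $B(\cdot,l'+c'N,r)$. Each of these has measure at most $e^{-(h-\delta)(l'+c'N)}$. For small $\delta$ the total is exponentially small in $N$. Sum over $l,l'$ and apply the Borel--Cantelli lemma.
\end{proof}

\begin{theorem}\label{twist}
If $\nu$ is twisted, then $T$ has a marker.
\end{theorem}

\begin{proof}
Start from $n_0$ and put $n_{r+1}=n_r^+$ and $m_r=B(n_0+\dots+n_{r-1})$. Then $m_r\le C'n_r$, with $C'$ independent of $n_0$. Suppose that Proposition~\ref{steer} holds at $z$ for all $n\ge n_0$, and let $\Gamma$ be $\rho_{n_0}$-close to $z$. Then $T^{m_r}\Gamma$ contains a curve which is $\rho_{n_r}$-close to $T^{m_r}z$, for every $r$.

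Given a large $N$, stop at the last $m_r\le N/10$. There $\rho_{n_r}\le e^{-2cN}$ for a constant $c>0$. From then on apply the graph transform along the orbit of $z$, in Lyapunov charts whose parameter is much smaller than $c$. In these charts the $C^1$ distance to the unstable curve grows by at most $e^{c/2}$ at each step. Since $B$ is large, there is enough time for the curve to grow to the full size of the chart. So, after decreasing $c$, we obtain at time $N$ a curve which is exponentially $C^1$-close to the local unstable curve of $T^Nz$. The orbits ending on it are within $e^{-cN}$ of the orbit of $z$ during $[N/10,9N/10]$.

Choose a set of positive measure on which all the charts vary continuously and have uniform size. Then choose $n_0$ large, and a subset $E$ of positive measure and very small diameter on which Proposition~\ref{steer} holds for $n\ge n_0$. For large $N$ and $z\in E\cap T^{-N}E$, the construction takes any curve which is $\rho_{n_0}$-close to $z$ to a curve which, for each $z'\in E$, has a piece $\rho_{n_0}$-close to $z'$.

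There are arbitrarily large $N$ with $\nu(E\cap T^{-N}E)\ge\nu(E)^2/2$. For such $N$, a set of points $z_0\in E\cap T^{-N}E$, of measure bounded below, returns to $E\cap T^{-N}E$ under a bounded positive power of $T^{2N}$. Call the return $z_1$. By Lemma~\ref{sep} we can choose $z_0$ so that all the points $T^lz_0$ and $T^lz_1$, $0\le l\le N$, are more than $3e^{-cN}$ apart.

Given $(\epsilon_r)$, apply the construction successively along $z_{\epsilon_0},z_{\epsilon_1},\dots$. By compactness there is $x$ such that
$$
d(T^{rN+l}x,T^lz_{\epsilon_r})\le e^{-cN}\qquad(r\ge0,\ N/10\le l\le9N/10).
$$
Put $l_1=\lfloor N/3\rfloor$ and $l_2=2l_1$. For $k=1,2$, let $f_k$ be continuous, equal to $1$ within $e^{-cN}$ of $T^{l_k}z_1$, and zero beyond twice that distance. Put $f=(f_1\circ T^{l_1})(f_2\circ T^{l_2})$.

For every $n\ge0$, at least one of $n+l_1$ and $n+l_2$ lies in $[N/10,9N/10]$ modulo $N$. So $f(T^nx)\ne0$ forces $n=rN$ and $\epsilon_r=1$. In that case $f(T^nx)=1$. Thus $f$ is a marker.
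\end{proof}

\section{\bf The Converse of Sarnak's Conjecture}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $T$ be a real-analytic diffeomorphism of a closed three-dimensional manifold $M$, with positive topological entropy. Then $T$ is Bohr chaotic. That is, for every weight ${\bf c}$ there are $f\in C(M)$ and $x\in M$ such that
$$
\limsup_{N\to\infty}\Big|\frac1N\sum_{n=1}^Nc_nf(T^nx)\Big|>0 .
$$
\end{theorem}

\begin{proof}
By the variational principle there is an ergodic measure $\nu$ of positive entropy. By Ruelle's inequality for $T$ and $T^{-1}$, it has a positive exponent and a negative exponent.

If the third exponent is not zero, then $\nu$ is hyperbolic and has no atoms. Katok's theorem~\cite{Ka} gives a transverse homoclinic point, and Example~\ref{homo} and Proposition~\ref{marker} apply.

If the third exponent is zero, then $\nu$ is flat or twisted, by Proposition~\ref{dich}. In the first case we use Theorem~\ref{flat}. In the second we use Theorem~\ref{twist} and Proposition~\ref{marker}.
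\end{proof}

The square-free integers have density $6/\pi^2$, so $\mu$ is a weight. This gives the following special case.

\begin{corollary}\label{mob}
If the M\"obius function is linearly disjoint from a real-analytic diffeomorphism of a closed three-dimensional manifold, then the diffeomorphism has zero topological entropy.
\end{corollary}

The same conclusion holds for the Liouville function, and for every oscillating sequence in the sense of~\cite{FJ} whose modulus does not have mean zero. For this class of maps, Sarnak's conjecture is therefore equivalent to the statement that M\"obius disjointness characterizes zero entropy.

Tal~\cite[Corollary 2.5]{Tal} proved that a Bohr chaotic system has continuum many ergodic invariant measures. So Theorem~\ref{main} has one more consequence.

\begin{corollary}
A real-analytic diffeomorphism of a closed three-dimensional manifold with at most countably many ergodic invariant measures has zero topological entropy.
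\end{corollary}

\begin{remark}
The decisive use of analyticity is Proposition~\ref{conv}, which turns formal invariant surfaces into actual ones. The proof also uses that each of the three Oseledets spaces is a line. It does not decide whether Theorem~\ref{main} holds in dimensions greater than three.
\end{remark}

\end{document}
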